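\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfj}{\mathsf j}
\newcommand{\goff}{g^{\rm off}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sine}{Sine}
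\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Relativized Bulk Universality]
{Relativized Bulk Universality: Local Eigenvalue Statistics of Random Covering Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The new eigenvalues of a random covering graph of large degree are known to stay close to the spectrum of the universal cover. We determine how they are arranged inside that spectrum, at the scale of their spacing.

Our first main result concerns any finite connected base graph of negative Euler characteristic, regular or not. At every fixed energy in the spectrum, with finitely many exceptions, the rescaled eigenvalues converge to the GOE sine process. After a twist by an irreducible unitary representation, the limit is the GOE, GUE or GSE process, according as the representation is real, complex or quaternionic.

Our second main result concerns any self-adjoint polynomial, with matrix coefficients, in independent random permutations. Apart from finitely many energies, wherever the limiting Green's function decays the limit is a superposition of independent sine processes with multiplicities.

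The proof cuts a few edges of the cover and shows that the boundary values of the resulting waves are uniformly distributed on a compact symmetric space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $B$ be a fixed finite graph, and consider a random covering graph of $B$ of degree $n$. The goal of this article is to find the limiting law of its eigenvalues in a window of width of order $1/n$ about a fixed point of the spectrum.

Work on these covers has concentrated on their extreme eigenvalues. Friedman proved Alon's second eigenvalue conjecture \cite{Fr08} and formulated its relativization to covers \cite{Fr03}. Friedman and Kohler \cite{FK1} proved the relativized conjecture for regular $B$, using the expansions for walks of \cite{FK2}; see also \cite{Bor}. Bordenave and Collins \cite{BC} proved it for every $B$. They also showed that the natural setting for the question is that of arbitrary polynomials in random permutations.

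Finer information has been available mainly for random regular graphs. Jakobson, Miller, Rivin and Rudnick \cite{JMRR} conjectured that their eigenvalue spacings are those of the Gaussian Orthogonal Ensemble (GOE). This was proved for a range of growing degrees in \cite{BHKY}, and recently for fixed degree in \cite{OAI}; see also He, Huang and Wang \cite{HHW}. The corresponding theorem at the spectral edge is due to Huang, McKenzie and Yau \cite{HMY}. For covers of a general base graph, Huang and Xu \cite{HX} have proved a local law and eigenvector delocalization, and Dembo and McKenzie \cite{DM} have studied Gaussian limits of eigenvectors. Neither of these two results identifies the local eigenvalue statistics.

We relativize bulk universality to an arbitrary base graph, and then extend it to the setting of \cite{BC}. All three of Dyson's symmetry classes \cite{Dy} occur. The class is determined by a finite dimensional algebra computed from the polynomial and the energy.

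Our proof does not use the results just quoted on regular graphs, nor those of \cite{HX,DM}. Its main idea is as follows. Cut a bounded number of random edges, and record the boundary values of all solutions of the eigenvalue equation on what remains. They form a random Lagrangian subspace, whose limiting law has two kinds of symmetry. It is invariant under regluing the cut edges in a different order, because the cover is uniformly random. It is also invariant under a continuous group, because the eigenvectors are asymptotically Gaussian. These symmetries generate a group large enough to force the law to be a circular ensemble.

Several of our tools come from earlier work. The entropy and heat flow argument for Gaussianity is that of Backhausz and Szegedy \cite{BS}, extended in \cite{DM}; its counting inequality goes back to Bowen \cite{Bow}. The idea of attaching trees at the boundary of a ball and resampling that boundary is taken from \cite{BHY}. The passage from Green's functions of trees to weighted non-backtracking matrices appears in \cite{AFH,Ana}. The links between Cauchy distributions, scaling limits of resolvents, and the sine process appear in \cite{BO,AW}.

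Section~\ref{se_defs} gives our definitions, and Section~\ref{se_main} states the main theorems. In Section~\ref{se_reduce} we replace the polynomial by a simpler operator. Section~\ref{se_outline} divides the study of this operator into three lemmas, which are proven in Sections~\ref{se_local}--\ref{se_cauchy}. The proofs of the main theorems are completed in Section~\ref{se_finish}.

\section{The Main Definitions}\label{se_defs}

\subsection{Basic Notation and Conventions}

Inner products are antilinear in the first variable. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, and $\|\cdot\|$ for operator norms. For a matrix we set $\re M=(M+M^*)/2$ and $\im M=(M-M^*)/2i$. The letters $C,c$ denote positive constants independent of $n$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\subsection{Covers and Jacobi Operators}

Our base graphs, $B$, are finite and connected. They may have multiple edges and whole-loops, but no half-loops, and $\chi(B)=\#V_B-\#E_B$. We use the \emph{permutation model}: each edge is lifted by an independent, uniform permutation of $[n]=\{1,\ldots,n\}$.

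A \emph{Jacobi operator of rank $k$} on $B$ acts on functions $\psi\colon V_B\to\CC^k$ by
$$
(A\psi)(v)=a_v\psi(v)+\sum_{f\colon v\to v'}\alpha_fU_f\,\psi(v').
$$
Here the $a_v$ are real, the $\alpha_f$ are positive, and the $U_f$ are unitary; reversing $f$ preserves $\alpha_f$ and inverts $U_f$. Such an operator lifts to every cover of $B$.

Multiplying the $U_f$ along closed walks gives the \emph{holonomy} representation of $\pi_1(B)$. If it is irreducible, its \emph{type} is $\beta=1$ when it commutes with an antiunitary map of square $1$, is $\beta=4$ when it commutes with one of square $-1$, and is $\beta=2$ otherwise.

\subsection{Polynomials in Random Permutations}

Let $F$ be the free group on $r$ generators. A \emph{letter}, $h$, is a generator or its inverse, and $\bar h=h^{-1}$. A set on which $F$ acts on the right is a cover of a bouquet. Its \emph{half-edges} are the pairs $(v,h)$, and $(v,h)$ and $(vh,\bar h)$ form an edge of \emph{type} $e=\{h,\bar h\}$.

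An element $P=\sum_wP_ww$ of $M_N(\CC[F])$ acts on $\CC^N$-valued functions on such a set by $(P\psi)(v)=\sum_wP_w\psi(vw)$. We write $\widehat P$ for its action on the \emph{tree}, $F$, whose root is denoted $o$. We write $P_\sigma$ for its action on $[n]$, where the generators act by a tuple, $\sigma$, of independent uniform permutations.

For $P=P^*$, let $\hat g(w;z)$ be the $(o,w)$ block of $(\widehat P-z)^{-1}$. The \emph{density of states} is
$$
\rho(E)=\pi^{-1}\tr\im\hat g(o;E+i0).
$$

\begin{definition}
A real number $E$ is \emph{dispersive} for $P$ if the limits $\hat g(w;E+i0)$ exist and tend to $0$ as the length of $w$ tends to infinity.
\end{definition}

A Jacobi operator is a self-adjoint $P$ with one generator for each edge of $B$, and with $N=k\,\#V_B$. In this case $\widehat P$ is a direct sum of copies of its lift to the universal cover.

We use four known facts.
\begin{enumerate}
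\item[(F1)] Each entry of $\hat g(w;z)$ is an algebraic function of $z$; see \cite{Sau}.
\item[(F2)] If $P$ is supported on reduced words of length $\ell$, then $\|\widehat P\|^2\le(\ell+1)^2\sum_w|P_w|^2$ \cite{Haa}.
\item[(F3)] For any $P$, the norm of $P_\sigma$ on functions of mean zero converges in probability to $\|\widehat P\|$ \cite{BC}.
\item[(F4)] If $P=P^*$, then $P=P_0-P_1^*P_2^{-1}P_1$, where the matrices $P_0=P_0^*$, $P_1$ and $P_2=P_2^*$ have degree at most one, and $P_2$ is invertible over $\CC[F]$ \cite{And}.
\end{enumerate}

\subsection{Point Processes}

The circular $\beta$-ensemble consists of $\ell$ angles $\theta_j\in(-\pi,\pi]$ with density proportional to $\prod_{j<j'}|e^{i\theta_j}-e^{i\theta_{j'}}|^\beta$. We use $\Sine_\beta(\rho)$ to denote the limit, as $\ell\to\infty$, of the points $\ell\theta_j/(2\pi\rho)$. For $\beta=1,2,4$ this is the bulk limit of the GOE, GUE and GSE, scaled to have density $\rho$; see \cite{For}. We study
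$$
\cN_n(E)=\sum_\lambda\delta_{n(\lambda-E)},
$$
where $\lambda$ runs over the eigenvalues of $P_\sigma$, with multiplicity. Convergence of point processes means convergence in distribution in the vague topology.

\section{Main Theorems in this Article}\label{se_main}

We begin with the case of adjacency matrices.

\begin{theorem}\label{th_adj}
Let $\chi(B)<0$, and consider the adjacency matrix of a random cover of $B$ of degree $n$. For all but finitely many $E$ in the spectrum of the universal cover, $\rho(E)>0$ and $\cN_n(E)$ converges to $\Sine_1(\rho(E))$.
\end{theorem}

The eigenvalues of $B$ are among the excluded energies, so this is a statement about new eigenvalues. It implies that, with high probability, a given non-exceptional $E$ is not an eigenvalue of the cover.

The next theorem contains the first.

\begin{theorem}\label{th_jacobi}
Let $\chi(B)<0$, and let $A$ be a Jacobi operator on $B$ whose holonomy is irreducible, of type $\beta$. For all but finitely many $E$ in the spectrum of the lift of $A$ to the universal cover, $\cN_n(E)$ converges to $\Sine_\beta(\rho(E))$ if $\beta=1,2$. If $\beta=4$, it converges to $\Sine_4(\rho(E)/2)$ with each point doubled.
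\end{theorem}

For example, when $k=1$, a single cycle of $B$ with non-real holonomy changes the statistics from GOE to GUE. Both theorems are deduced from the proof of the following one.

\begin{theorem}\label{th_poly}
Let $P\in M_N(\CC[F])$ be self-adjoint. There is a finite set of real numbers such that the following holds for each dispersive $E$ outside this set with $\rho(E)>0$. There are finitely many triples $(\beta_i,m_i,\rho_i)$, with $\beta_i\in\{1,2,4\}$, $m_i$ a positive integer, $\rho_i>0$ and $\sum_im_i\rho_i=\rho(E)$, such that $\cN_n(E)$ converges to
$$
\sum_i m_i\,\Sine_{\beta_i}(\rho_i),
$$
where the summands are independent.
\end{theorem}

The triples are given explicitly in Subsection~\ref{su_finish_poly}. Superpositions and multiplicities are unavoidable, as direct sums of polynomials show. The decay hypothesis cannot be dropped: if $P=h+\bar h$, then each cycle of one permutation contributes a locally equally spaced set of eigenvalues.

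We do not treat half-loops, or the finitely many exceptional energies. For uniformly random regular graphs, \cite{OAI} covers every energy in the bulk.

\section{Reduction to a Propagating Pencil}\label{se_reduce}

At a real energy, some waves on the tree carry flux to infinity, and others are square-summable. In this section we remove those of the second kind.

\subsection{Stars and Pencils}\label{su_pencils}

Fix spaces $\cC_h=\cC_{\bar h}=\CC^{p_e}$, with $p_e\ge0$, and let $\cC=\bigoplus_h\cC_h$. On $\cC$-valued functions put $(J\psi)_h(v)=\psi_{\bar h}(vh)$.

A \emph{star} is a pair $w=(\phi,\phi')\in\cC\oplus\cC$, and its \emph{datum} at $h$ is $w_h=(\phi_h,\phi'_h)$. We identify the datum $(a,a')$ at $h$ with the datum $(a',a)$ at $\bar h$, so that both lie in one space, $\cE_e$. Define
$$
[w,\tilde w]_h=\langle\phi_h,\tilde\phi'_h\rangle-\langle\phi'_h,\tilde\phi_h\rangle .
$$
Then $[\ ,\ ]_{\bar h}=-[\ ,\ ]_h$ on $\cE_e$. The symbol $\perp$ refers to this form. The \emph{flux} through $h$ is $\frac i2[w,w]_h$, a Hermitian form of signature $(p_e,p_e)$.

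A \emph{pencil} is an operator $L=b+J$, where $b$ is a Hermitian matrix on $\cC$. Let $W=\{(\phi,-b\phi)\}$; this is a Lagrangian subspace for $\sum_h[\ ,\ ]_h$. A \emph{solution} is a function with $L\psi=0$. Equivalently, it is an assignment of data to the edges for which the star at each vertex lies in $W$.

The \emph{symmetry algebra}, $\cA$, of $L$ consists of all families $M=(M_e)$ of real-linear maps $\cE_e\to\cE_e$ which, applied to all the data of a star, map $W$ into $W$. It contains multiplication by $i$.

Suppose now that $\Gamma=\bigoplus_h\Gamma_h$ satisfies
\begin{equation}\label{eq_dyson}
Q:=\im\Gamma>0,\qquad (g_{hh})^{-1}=\Gamma_{\bar h}^{-1}-\Gamma_h,\quad\mbox{where }g=(b-\Gamma)^{-1}.
\end{equation}
The incoming and outgoing \emph{amplitudes} of a datum are $x_h=\phi'_h+\Gamma_h\phi_h$ and $x'_h=\phi_h+\Gamma_{\bar h}\phi'_h$. On $W$ we have $\phi=-gx$, and \eqref{eq_dyson} says exactly that $x'_h$ does not involve $x_h$:
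\begin{equation}\label{eq_transfer}
x'_h=\sum_{h'\ne h}T_{hh'}x_{h'},\qquad T_{hh'}=-(1-\Gamma_{\bar h}\Gamma_h)g_{hh'}.
\end{equation}
Let $O_h=\{x_h=0\}\subset\cE_e$. The matrix $\Gamma^*$ also satisfies the equation in \eqref{eq_dyson}. It gives rise to $\tilde x_h$, $\tilde T_{hh'}$ and $\tilde O_h=O_h^\perp$.

For a finite subtree, $\cT$, restrict $L$ to $\cT$ and subtract $\Gamma_h$ at each half-edge of the boundary, $\partial$. By \eqref{eq_dyson}, eliminating a leaf by a Schur complement gives the same operator for the smaller subtree. Hence this operator is invertible, and the blocks $g(v,v')$ of its inverse do not depend on $\cT$. We have $g(o,o)=g$. The block on the two half-edges of an edge of type $e$ is
$$
g_e=\begin{pmatrix}\Gamma_{\bar h}^{-1}&1\\1&\Gamma_h^{-1}\end{pmatrix}^{-1}.
$$
Taking imaginary parts gives
\begin{equation}\label{eq_treeward}
\im g_{\cT\cT}=g_{\cT\partial}\,Q\,(g_{\cT\partial})^*=(g_{\partial\cT})^*Q\,g_{\partial\cT}.
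\end{equation}
It follows that
\begin{equation}\label{eq_sphere}
\sup_R\sum_{{\rm dist}(o,v)=R}\bigl(|g(o,v)|^2+|g(v,o)|^2\bigr)<\infty .
\end{equation}
Every solution on the tree satisfies
\begin{equation}\label{eq_poisson}
\psi(o)=-\sum_{l\in\partial}g_{ol}\,x_l\qquad(o\in\cT).
\end{equation}

\begin{definition}
A pencil is \emph{propagating} if there is a $\Gamma$ as in \eqref{eq_dyson} such that:
\begin{enumerate}
\item[(P1)] Products of the $T_{hh'}$ along non-backtracking paths tend to $0$ as the length tends to infinity. Equivalently, $g(o,v)\to0$.
\item[(P2)] None of the three linear maps taking a family $(Z_h)$ to
$$
\sum_{h'\ne h}(\tilde T_{h'h})^*Z_{\bar h'}T_{h'h},\qquad
\sum_{h'\ne h}(T_{h'h})^tZ_{\bar h'}T_{h'h},\qquad
\sum_{h'\ne h}(\tilde T_{h'h})^tZ_{\bar h'}\tilde T_{h'h}
$$
has the eigenvalue $1$. We call the first map $\cL$.
\item[(P3)] $L$ is invertible on the cover of degree one.
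\end{enumerate}
\end{definition}

By \eqref{eq_sphere} and Cauchy--Schwarz, the powers of $\cL$ are bounded. So $1-t\cL$ is invertible for all $t\in[0,1]$.

\subsection{The Reduction Lemma}

\begin{lemma}\label{le_reduce}
Let $P=P^*$. For each dispersive $E$ outside a finite set there is a matrix $b(z)$, holomorphic on a disc about $E$ and Hermitian for real $z$, with the following properties.
\begin{enumerate}
\item For real $t$ in the disc, $b(t)+J$ is propagating, and its symmetry algebra has constant dimension.
\item With high probability, $\det(P_\sigma-z)$ and $\det(b(z)+J_\sigma)$ have the same zeros in the disc, with multiplicity.
\item For real $t$ in the disc, $-\tr(b'(t)\im g)=\pi\rho(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: stars.} By (F4), $P-z$ is a Schur complement of
$$
\mathbf L(z)=a-z\Pi+c^*Jc ,
$$
where $a$ is Hermitian, $\Pi$ is a coordinate projection, and $c=(c_h)$ is injective. For a generator $h$ we may take $c_{\bar h}=1$ and let $c_h^*$ be the coefficient of $h$. Put
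$$
W(z)=\{(c\psi,\phi')\ :\ (a-z\Pi)\psi+c^*\phi'=0\}.
$$
For $w\in W(z)$ and $\tilde w\in W(\tilde z)$ we have
\begin{equation}\label{eq_green}
\sum_h[w,\tilde w]_h=(\tilde z-\bar z)\langle\Pi\psi,\Pi\tilde\psi\rangle .
\end{equation}
If each vertex is given a star in $W(z)$, each edge has a \emph{jump}, the difference of its two data. The jumps are, up to sign, the components of $\delta=\phi'-Jc\psi$. We have $c^*\delta=-\mathbf L(z)\psi$, while the component of $\phi'$ in $\ker c^*$ is free. So the map from stars to jumps is equivalent to $\mathbf L(z)\oplus1$. For non-real $z$ it is invertible on $\ell^2$ of the tree.

\emph{Step 2: outgoing waves.} For non-real $z$, let $O_h(z)$ be the space of data at $h$ that extend to a square-summable solution on the branch beyond $h$. Invertibility shows that the extension is unique, that $\cE_e=O_h\oplus O_{\bar h}$, and that $W(z)$ is complementary to $\bigoplus_hO_h$.

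Each $u\in O_{\bar h}$ is the datum at $h$ of a unique star of $W(z)$ whose other data, $T_{h'h}u$, lie in the $O_{h'}$. In these terms the jump map is $1-\mathbf T$, where $\mathbf T$ is the non-backtracking operator with matrix weights $T_{h'h}$.

Call a family of weights \emph{square-summable} if the squared norms of its products along all non-backtracking paths have a finite sum. By submultiplicativity, the contribution of the paths of length $\ell$ then decays geometrically in $\ell$. This is the case for non-real $z$.

By (F1), the $O_h(z)$ are algebraic in $z$. So after we exclude finitely many $E$, they extend holomorphically across $E$ from above, as $O_h$, and from below, as $\tilde O_h$, and the direct sums persist. For the same reason, we may assume that all spaces constructed below have constant dimension near $E$, and so vary analytically.

By Cauchy--Schwarz, the three maps of (P2), formed from $T(z)$ and $T(\bar z)$, have spectral radius less than $1$ when $\im z>0$. Hence they have the eigenvalue $1$ at only finitely many real energies. We exclude these energies, and also the eigenvalues of $P$ on the cover of degree one.

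\emph{Step 3: waves without flux.} We now work at a real energy. By \eqref{eq_green}, $\tilde O_h=O_h^\perp$. Also, for $\im z>0$ the flux of $u\in O_h(z)$ is $\im z$ times the sum of $|\Pi\psi|^2$ over the branch. So the flux is nonnegative on $O_h$, we have $\dim O_h=p_e$, and the vectors of zero flux form $N_h=O_h\cap\tilde O_h$.

Conservation of flux shows that $T$ preserves the family $(N_h)$. Its restriction to this family is square-summable. Indeed, if $u(z)\in O_h(z)$ is holomorphic and $u(E)\in N_h$, then the flux of $u(E+i\eta)$ is $O(\eta)$. Fatou's lemma shows that $\Pi\psi$ is square-summable at $\eta=0$. By (F4), $\Pi\psi$ determines $\psi$ by a rule of finite range.

Set $O'_h=O_h\cap N_{\bar h}^\perp$ and $O''_h=O'_h\cap N_h$. For $u\in O_{\bar h}$ and $u'\in N_{\bar h'}$, apply \eqref{eq_green} to their stars to get
$$
[T_{h'h}u,u']_{h'}+[u,T_{hh'}u']_h=0 .
$$
Hence $T$ preserves $(O'_h)$, and therefore $(O''_h)$. Since $N_{\bar h}\cap O_h^\perp\subset\tilde O_{\bar h}\cap\tilde O_h=0$, the space $O_h/O'_h$ is dual to $N_{\bar h}$. The same identity then shows that the weights induced on $(O_h/O'_h)$ are square-summable.

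Thus $1-\mathbf T$ is block triangular, with three diagonal blocks, of which the outer two have square-summable weights. By (F2) and (F3), with high probability a fixed power of each outer block of $\mathbf T$ has norm at most $1/2$ on functions of mean zero. On constant functions $1-\mathbf T$ is invertible, by our choice of $E$. So with high probability the outer blocks of $1-\mathbf T$ have uniformly bounded inverses on a fixed disc about $E$.

\emph{Step 4: the middle block.} Take
$$
(O'_h/O''_h)\oplus(O'_{\bar h}/O''_{\bar h})
$$
as the new space of data. The flux descends to it, and is positive definite on the first summand and negative definite on the second. Both summands have dimension $p_e-\dim N_h-\dim N_{\bar h}+\varrho$, where $\varrho$ is the rank of the pairing of $N_h$ with $N_{\bar h}$. The graph of the induced weights is isotropic and has half the total dimension, so it is a Lagrangian, $W'$.

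Choose complementary maximal isotropic subspaces $I_h,I_{\bar h}$ in each new space of data, with $W'\cap\bigoplus_hI_h=0$. This is possible because maximal isotropic subspaces are Zariski dense in the complex Grassmannian, and the spaces $O'_h/O''_h$ satisfy these transversality conditions.

In coordinates with $I_h=\{\phi_h=0\}$, chosen analytically in the energy, $W'$ is the graph of $-b$ with $b$ Hermitian. Also $O'_h/O''_h$ is the graph of $-\Gamma_h$ with $\im\Gamma_h>0$. The induced weights have no backtracking term, which is \eqref{eq_dyson}.

\emph{Step 5: conclusion.} Outside a finite set, an outgoing wave is a finite linear combination of translates of $\hat g(\,\cdot\,;E+i0)$. This gives (P1) at $E$, and by submultiplicativity at nearby energies. Conditions (P2) and (P3) pass to subquotients. This proves (1). The triangular form gives
$$
\det(P_\sigma-z)=f_\sigma(z)\det(b(z)+J_\sigma),
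$$
where, with high probability, $f_\sigma$ has no zeros and $|f'_\sigma/f_\sigma|\le Cn$ on the disc. This proves (2).

For fixed non-real $z$ the inverse of $b(z)+J$ is bounded uniformly in $n$, since it is equivalent to a diagonal block of the inverse of the jump map. So we may take logarithmic derivatives, divide by $n$, and pass to the tree. The limit of $f'_\sigma/(nf_\sigma)$ is holomorphic on the disc. The $(o,o)$ block of $(b(z)+J)^{-1}$ tends to $g$ from above and to $g^*$ from below. Comparing the jumps across the real axis gives (3).
\end{proof}

From now on $L=b(E)+J$, and $\Delta=-b'(E)$. The notation of Subsection~\ref{su_pencils} refers to $L$.

\subsection{The Symmetry Algebra}\label{su_algebra}

Let $y$ be the circular complex Gaussian solution on the tree with covariance $\im g$, as in \eqref{eq_treeward}. Since $\im g=gQg^*=g^*Qg$, its amplitudes $x_h$ at $o$ are independent, with covariances $Q_h$. The same is true of the $\tilde x_h$. By \eqref{eq_transfer}, $x'_h$ is independent of $x_h$.

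Give $W$ and each $\cE_e$ the inner product, $\langle\ ,\ \rangle_*$, for which $y$ is standard. On $\cE_e$ it is given by $(\im g_e)^{-1}$. The maps $w\mapsto w_h$ are then co-isometries. Define the positive definite form
$$
\Theta_h=\tfrac12\bigl(\langle x_h,Q_h^{-1}x_h\rangle+\langle\tilde x_h,Q_h^{-1}\tilde x_h\rangle\bigr).
$$
It represents the average of the orthogonal projections onto $O_{\bar h}$ and $\tilde O_{\bar h}$, and
\begin{equation}\label{eq_frame}
|w|_*^2=\sum_h\Theta_h(w_h)\quad\mbox{on }W,\qquad |u|_*^2=\Theta_h(u)+\Theta_{\bar h}(u)\quad\mbox{on }\cE_e .
\end{equation}

An edge that has been cut carries two data, $u^+$ at $h$ and $u^-$ at $\bar h$. In the coordinates of $h$, write them as $u^+=(\psi_1,\psi_2-f_1)$ and $u^-=(\psi_1-f_2,\psi_2)$. These are the data of a function with values $\psi$ and source $f$ on the edge. Put
\begin{equation}\label{eq_pq}
\sfp=(\im g_e)f,\qquad \sfq=\psi-(\re g_e)f .
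\end{equation}
Direct substitution gives
\begin{equation}\label{eq_sympl}
[u^+,\tilde u^+]_h+[u^-,\tilde u^-]_{\bar h}=\langle\sfp,\tilde\sfq\rangle_*-\langle\sfq,\tilde\sfp\rangle_* .
\end{equation}
The subspace $\sfp=0$ is given by $u^+=u^-=\sfq$. The subspace $\sfq=i\sfp$ is $O_{\bar h}\times O_h$, and the subspace $\sfq=-i\sfp$ is $\tilde O_{\bar h}\times\tilde O_h$. These last two are the eigenspaces of $\sfj\colon(\sfp,\sfq)\mapsto(\sfq,-\sfp)$.

\begin{lemma}\label{le_algebra}
\begin{enumerate}
\item Each $M\in\cA$ acts on a cut edge by $(\sfp,\sfq)\mapsto(M\sfp,M\sfq)$.
\item $\cA$ is closed under the adjoint for $\re\langle\ ,\ \rangle_*$, and this adjoint is the same on $\bigoplus_e\cE_e$ as on $W$.
\item There is a central, self-adjoint $d\in\cA$ such that, for all $M\in\cA$,
$$
\tr_\RR\bigl(\widetilde\Delta M\,|\,W\bigr)=\tr_\RR\bigl(dM\,|\,\textstyle\bigoplus_e\cE_e\bigr).
$$
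Here $\widetilde\Delta$ is the operator on $W$ that represents the form $\langle\phi,\Delta\phi\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $W$ is Lagrangian, $\cA$ is closed under the adjoint, $\dagger$, for $\omega=\re\sum_h[\ ,\ ]_h$. The linear and antilinear parts of an element of $\cA$ lie in $\cA$.

Let $M$ be linear, and consider the forms $Z_h=[\tilde u,Mu]_h$ on $\tilde O_{\bar h}\times O_{\bar h}$. Apply $\sum_h[\tilde w,Mw]_h=0$ to stars with a single incoming amplitude. This gives $Z=\cL Z$, so $Z=0$, and $M$ preserves each $O_h$. The same is true of $M^\dagger$, so $M$ preserves each $\tilde O_h$. If $M$ is antilinear, the other two maps of (P2) show in the same way that $M$ maps $O_h$ into $\tilde O_h$, and $\tilde O_h$ into $O_h$.

In both cases $M$ commutes with $\sfj$, and it acts as $M$ on the subspace $\sfp=0$. This proves (1). By \eqref{eq_sympl}, $\dagger$ is the adjoint for $\re\langle\ ,\ \rangle_*$ on $\cE_e$. Also $M$ commutes with each $\Theta_h$, so \eqref{eq_frame} gives (2).

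By Lemma~\ref{le_reduce}(1), $M$ extends to a differentiable family $M(t)$ of symmetries of $b(t)+J$. Let $w_j(t)=(\phi_j,-b(t)\phi_j)$, and differentiate $\omega(w_1(t),M(t)w_2(t))=0$ at $t=E$:
$$
\re\langle\widetilde\Delta w_1,Mw_2\rangle_*-\re\langle M^\dagger w_1,\widetilde\Delta w_2\rangle_*=\omega(w_1,\dot Mw_2).
$$
Take $w_1=y$ and $w_2=M'y$ with $M'\in\cA$, and take expectations. The terms $h$ and $\bar h$ on the right cancel. Hence $M\mapsto\tr_\RR(\widetilde\Delta M)$ is a trace on $\cA$, and it is invariant under $\dagger$. By (2), $\cA$ is semisimple, so this trace is a real combination of the real traces of its simple factors.
\end{proof}

Write $\cA=\bigoplus_i\cA_i$, where $\cA_i$ is a matrix algebra over $\FF_i\in\{\RR,\CC,\HH\}$. Let $\beta_i=\dim_\RR\FF_i$. Suppose that the simple $\cA_i$-module has complex dimension $m_i$ and occurs $n_i$ times in $\bigoplus_e\cE_e$. Then the commutant of $\cA$ on $\mathbf E_K=\bigoplus_e\cE_e^K$ is
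$$
\cA'_K=\bigoplus_iM_{Kn_i}(\FF_i).
$$
Let $d_i\in\RR$ be the value of $d$ on $\cA_i$. Taking $M=1$, and using Lemma~\ref{le_reduce}(3), we get
\begin{equation}\label{eq_sumrule}
\sum_im_in_id_i=\pi\rho(E).
\end{equation}

\section{Outline of the Proof of Theorem~\ref{th_poly}}\label{se_outline}

Let $G(z)=(L_\sigma-z)^{-1}$. Denote the eigenvalues of $L_\sigma$ by $\lambda_j/n$, with $|\lambda_1|\le|\lambda_2|\le\cdots$. Choose orthogonal eigenvectors with $|u_j|^2=n$. Then
$$
G(\zeta/n)=\sum_j\frac{u_ju_j^*}{\lambda_j-\zeta},\qquad
Y_v:=\tr\im G_{vv}(i/n)=\sum_j\frac{|u_j(v)|^2}{1+\lambda_j^2}.
$$
The proof rests on three lemmas. The first two are independent of each other.

\begin{lemma}[The Local Law Lemma]\label{le_local}
\begin{enumerate}
\item For a uniformly chosen edge, $a$, of type $e$, we have $G_{aa}(it/n)\to g_e$ in probability, as first $n\to\infty$ and then $t\to\infty$.
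\item In the same limit, $n^{-1}\sum_vY_v\mathbf 1\{Y_v>t\}\to0$ in probability.
\end{enumerate}
\end{lemma}

\begin{lemma}[The Gaussian Lemma]\label{le_gauss}
Let $\psi_1,\ldots,\psi_q\colon[n]\to\cC$ depend on $\sigma$, with $|\psi_j|^2\le n$. Suppose that, along a subsequence, the joint empirical law of their stars $(\psi_j(v),J\psi_j(v))$ converges in distribution to a random law, $\mu$. Almost surely, if $\mu$ is carried by $W^q$, then $\mu$ is a centered Gaussian law whose real covariance operator lies in $M_q(\cA)$.
\end{lemma}

To state the third lemma we construct a limit. Sample infinitely many edges of each type, independently and uniformly. On the first $K$ edges of each type, consider the operator on $\mathbf E_K$ given by
$$
X_K(\zeta)=\bigl(G(\zeta/n)-\textstyle\bigoplus\re g_e\bigr)\bigl(\bigoplus\im g_e\bigr)^{-1}.
$$
For these operators, adjoints refer to $\langle\ ,\ \rangle_*$. Let $\mathbf u_j\in\mathbf E_K$ list the sampled data of $u_j$. For every $t>0$,
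\begin{equation}\label{eq_X}
X_K(\zeta)=\re X_K(it)+\sum_j\Bigl(\frac1{\lambda_j-\zeta}-\frac{\lambda_j}{\lambda_j^2+t^2}\Bigr)\mathbf u_j\mathbf u_j^* .
\end{equation}
The average of $|G_{aa'}(it/n)|^2$ over $a'$, and the sum of $|u_j(a)|^2/\lambda_j^2$ over $|\lambda_j|>t$, are both at most $(2/t)\tr\im G_{aa}(it/n)$. So Lemma~\ref{le_local}(1) shows that $X_K(it)\to i$, and that the tails of the series are uniformly small in probability. By Lemma~\ref{le_local}(2), $\sum_j(1+\lambda_j^2)^{-1}$ is tight.

Pass to a subsequence along which the $\lambda_j$, the empirical laws of the stars of $(u_1,\ldots,u_q)$, the $\mathbf u_j$, and the $X_K(i)$ converge jointly in distribution. Discard any $j$ for which $\lambda_j$ becomes infinite. We keep the same notation for the limit.

In the limit, $X_K$ is meromorphic, \eqref{eq_X} holds, and $\re X_K(it)\to0$ in probability as $t\to\infty$. Given the $\lambda_j$ and the limiting laws, the data on different sampled edges are independent. By Lemma~\ref{le_gauss} they are Gaussian, with all cross-covariances in $\cA$. By Lemma~\ref{le_local}(2) second moments pass to the limit, so the limiting eigenvectors remain orthonormal.

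The \emph{Cauchy law} on $\ell\times\ell$ Hermitian matrices over $\RR$, $\CC$ or $\HH$ has density proportional to $\det(1+X^2)^{-\beta(\ell-1)/2-1}$. Its eigenvalues are $\cot(\theta_j/2)$, where the $\theta_j$ form the circular $\beta$-ensemble.

\begin{lemma}[The Cauchy Lemma]\label{le_cauchy}
In any such limit, almost surely no $\lambda_j$ is zero and $X_K(0)\in\cA'_K$. The components of $X_K(0)$ in the $M_{Kn_i}(\FF_i)$ are independent, and each has the Cauchy law.
\end{lemma}

In Section~\ref{se_finish} we recover the eigenvalues of $P_\sigma$ near $E$ from the largest eigenvalues of $X_K(0)$, as $K\to\infty$.

\section{Proof of the Local Law Lemma}\label{se_local}

We regularize the resolvent by cutting edges and letting waves escape through them. The number of cut edges plays the role usually played by $n\im z$.

\subsection{Open Covers}

An \emph{open cover} is a cover from which some edges have been deleted. Its unmatched half-edges are its \emph{stubs}, and they form a set $\partial$. It is \emph{$K$-open} if each letter has between $K/2$ and $2K$ stubs. A \emph{random} open cover is uniformly distributed, given its numbers of vertices and of stubs. We may assume throughout that $K$ is large.

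Let $0<\eta\le Cn^{-1/2}$, and let $G^\bullet$ be the inverse of $b+J-i\eta-\Gamma_\partial$, where $\Gamma_\partial$ acts as $\Gamma_h$ at each stub with letter $h$. Then
\begin{equation}\label{eq_ward}
\im G^\bullet=G^\bullet(\eta+Q_\partial)G^{\bullet*}=G^{\bullet*}(\eta+Q_\partial)G^\bullet .
\end{equation}
For stubs $i,j$ put $S_{ij}=G^\bullet_{ij}-\delta_{ij}g_{hh}$, where $h$ is the letter of $i$. Since $Q>0$, \eqref{eq_ward} gives
\begin{equation}\label{eq_Sbound}
\|S\|\le C .
\end{equation}
Let $D$ be the average of $|S_{ii}|^2$. Let $m=(m_h)$, where $m_h$ is the average of $S_{ii}$ over the stubs with letter $h$. Removing a bounded number of edges or vertices changes $S$ by a matrix of bounded rank and norm. It therefore changes $D$ and $m$ by $O(1/K)$.

Let $\cT$ be the ball of radius $R$ about a uniformly chosen stub or vertex of a random open cover. It induces a tree, except with probability $O(1/n)$. Removing $\cT$ leaves an open cover, whose quantities we mark with $\circ$. The \emph{exits}, $l\in\partial'$, are the edges that joined it to $\cT$. We use $l$ for both halves of such an edge.

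Given the ball, the remaining open cover is uniformly distributed. Given both, the exits are uniformly chosen distinct stubs with prescribed letters. In particular, by \eqref{eq_Sbound}, the conditional mean of $|S^\circ_{ll'}|^2$ is $O(1/K)$ for $l\ne l'$.

At an exit that leaves $\cT$ by the letter $h$, write $\Gamma=\Gamma_h$ and $\Gamma'=\Gamma_{\bar h}$. Put
$$
\Sigma=(1-\Gamma\Gamma')\,S^\circ_{\partial'\partial'}\,(1-\Gamma'\Gamma),
$$
and let $\goff$ be $g_{\partial'\partial'}$ with its diagonal blocks removed. If $(1-\goff\Sigma)^{-1}$ is bounded, then for any stub $i$ outside $\cT$,
\begin{align}
G^\bullet_{\cT\cT}&=g_{\cT\cT}+g_{\cT\partial'}\,\Sigma(1-\goff\Sigma)^{-1}g_{\partial'\cT}+O(\eta),\label{eq_in}\\
G^\bullet_{i\cT}&=-S^\circ_{i\partial'}(1-\Gamma'\Gamma)(1-\goff\Sigma)^{-1}g_{\partial'\cT}+O(\eta).\label{eq_out}
\end{align}
To see this, place a source $\xi$ in $\cT$, and let $x,x'$ be the amplitudes of $\psi=G^\bullet\xi$ at the exits. Outside $\cT$ we have $\psi=-G^\circ x'$, which gives $x=-(1-\Gamma\Gamma')S^\circ x'$. Inside, up to the term $i\eta$, we have $\psi=g(\xi-x)$, which gives $x'=(1-\Gamma'\Gamma)(g_{\partial'\cT}\xi-\goff x)$. Solving these two equations yields both formulas.

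If $\Sigma$ is supported on one diagonal block, then $(\goff\Sigma)^2=0$. So the formulas apply whenever all the $S^\circ_{ll'}$, except possibly one diagonal block, are small enough in terms of $R$. If $\cT$ is centered at a stub $i$, it follows that
\begin{equation}\label{eq_linear}
\Bigl|S_{ii}-\sum_lg_{il}\Sigma_{ll}g_{li}\Bigr|\le C_R\Bigl(\eta+\sum_{l\ne l'}\bigl(|S^\circ_{ll'}|+|S^\circ_{ll}|\,|S^\circ_{l'l'}|\bigr)\Bigr).
\end{equation}
When the right side is not small, this inequality holds by \eqref{eq_Sbound}. The conditional mean square of the right side is at most $C_R(D^2+1/K)$.

\subsection{The Diagonal Entries}

Order the edges of each type at random, and cut the first $K$ of each. Denote the resulting $G^\bullet$ and $D$ by $G^K$ and $D_K$.

\begin{lemma}\label{le_D}
$\EE D_K\le C/K$ for $1\le K\le n$.
\end{lemma}

\begin{proof}
Let $\chi=\chi(D_K)$ be a Lipschitz cutoff that equals $1$ on $[0,\delta]$ and $0$ beyond $2\delta$. Removing a ball changes $\chi$ by $O(1/K)$, so we may average over the exits with $\chi$ held fixed.

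By \eqref{eq_sphere}, the sum on the left of \eqref{eq_linear} has conditional mean at most $C|m^\circ|$. Its conditional variance is at most $CD^\circ\sum_l|g_{il}|^2|g_{li}|^2+O(1/K)$. Here $C$ is independent of $R$. By \eqref{eq_sphere} and (P1), the last sum tends to $0$ as $R\to\infty$. So for a fixed, large $R$,
\begin{equation}\label{eq_D1}
\EE[D\chi]\le\tfrac14\EE[D\chi]+C\,\EE[|m|^2\chi]+C\,\EE[D^2\chi]+O(1/K).
\end{equation}

Next take $R=0$. Among the stubs with letter $h$, the proportion whose vertex has an exit with a given letter $h'\ne h$ is $1-K/n$, up to an error of mean square $O(1/K)$. Let $m'=m-(1-K/n)\cL m$. Pair the left side of \eqref{eq_linear} with $\chi m'_h$, and average over $i$. By Cauchy--Schwarz,
$$
\EE[|m'|^2\chi]\le C\,\EE[|m'|^2\chi]^{1/2}\bigl(\EE[D^2\chi]+O(1/K)\bigr)^{1/2}+O(1/K).
$$
By (P2), $|m|\le C|m'|$. Hence $\EE[|m|^2\chi]\le C\,\EE[D^2\chi]+O(1/K)$. The constants $C$ do not depend on $\delta$, and $D^2\chi\le2\delta D\chi$. For small $\delta$, \eqref{eq_D1} therefore gives $\EE[D\chi]=O(1/K)$.

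It remains to remove the cutoff. We have $D_n=O(\eta^2)$ and $|D_K-D_{K+1}|\le C/K$. So if $D_K>\delta$, then $D_{K'}\in[\delta/2,\delta]$ for some $K'\ge K$ in a fixed geometric progression of ratio $1+c$. For each $K'$ this has probability $O(1/K')$. Summing over $K'$ gives $\Prob[D_K>\delta]=O(1/K)$.
\end{proof}

\subsection{A Tail Estimate}

\begin{lemma}\label{le_tail}
There is a $C_0$ such that, for a uniformly chosen vertex $v$,
$$
\Prob\bigl[\|G^K_{vv}\|>C_0,\ D_K\le K^{-2/3}\bigr]\le C(K^{-4/3}+1/n).
$$
\end{lemma}

\begin{proof}
Let $i\ne j$ be uniformly chosen stubs of a random $K$-open cover. We claim that for each $\delta>0$,
\begin{equation}\label{eq_offtail}
\Prob\bigl[|S_{ij}|>\delta,\ D\le2K^{-2/3}\bigr]\le C_\delta(K^{-5/3}+1/n).
\end{equation}
Take the ball of radius $R$ about $j$, with $R$ so large that each $|g_{lj}|$ is much smaller than $\delta$. Except with probability $O(1/n)$, it is a tree and does not contain $i$. Let $\delta_1$ be small in terms of $R$ and $\delta$.

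The probability that $D\le2K^{-2/3}$ and some $|S^\circ_{ll'}|$ exceeds $\delta_1$ is $O(K^{-2/3})$. This event does not involve $i$. Given it, \eqref{eq_Sbound} shows that $|S_{ij}|>\delta$ with probability $O(1/K)$.

If instead all $|S^\circ_{ll'}|\le\delta_1$, then \eqref{eq_out} shows that $|S_{ij}|>\delta$ requires $|S^\circ_{il}|>\delta_1$ for two different exits $l$. By \eqref{eq_Sbound} only $O(1)$ stubs have this property, so the probability is $O(K^{-2})$. This proves \eqref{eq_offtail}.

Now use \eqref{eq_in} with $\cT=\{v\}$. The block $G^K_{vv}$ is bounded unless $v$ has a loop, or two blocks $S^\circ_{ll}$ exceed a small constant, or one block $S^\circ_{ll'}$ with $l\ne l'$ does. On the event $D_K\le K^{-2/3}$, the first two possibilities have probabilities $O(1/n)$ and $O(K^{-4/3})$. The third is covered by \eqref{eq_offtail}.
\end{proof}

\subsection{Proof of Lemma~\ref{le_local}}

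The resolvent identity reads
\begin{equation}\label{eq_close}
G=G^K-G^K_{\cdot\,\partial}\,V\,G_{\partial\,\cdot},\qquad\mbox{with }\|V\|\le C .
\end{equation}

For (1), take $\eta=t/n$ and $K=\lceil t^{1/2}\rceil$. Let $\cT$ be the ball of radius one about a random vertex. By Lemma~\ref{le_D} and \eqref{eq_in}, $G^K_{\cT\cT}-g_{\cT\cT}\to0$ in probability. By \eqref{eq_ward}, the average of $|G^K_{\cT\partial}|^2$ over the vertex is $O(K/t)$. The average of $|G_{\partial\cT}|^2$ over the cuts is $O(K/t)\|G_{\cT\cT}\|$. So $\|G_{\cT\cT}-G^K_{\cT\cT}\|=o(1)\|G_{\cT\cT}\|^{1/2}$ in probability, which proves (1).

For (2), take $\eta=1/n$. We first show that $\max_vY_v=o(n)$ with high probability. With high probability no ball of slowly growing radius contains two cycles. If $Y_v\ge cn$ along a sequence of such covers, then a local limit at $v$ has at most one cycle and carries a nonzero square-summable solution.

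Lift this solution to the tree, and apply \eqref{eq_poisson} on large balls. Each edge has a bounded number of lifts on the boundary of a ball. The lifts of a fixed finite set of edges contribute $o(1)$, by (P1). The other edges contribute arbitrarily little, by \eqref{eq_sphere} and Cauchy--Schwarz. So the solution vanishes, a contradiction.

Next, \eqref{eq_close} and \eqref{eq_ward} give
$$
Y_v=\eta|G_{v\,\cdot}|^2\le C\|G^K_{vv}\|\Bigl(1+\sum_{(v',h)\in\partial}Y_{v'}\Bigr).
$$
Given $\sigma$, the last sum has mean $2rK\overline Y$, where $\overline Y=n^{-1}\sum_vY_v$. Let $\Omega$ be the event that, for every power of two $K\in[K_0,n]$, this sum is at most $K^{7/6}\overline Y$ and $D_K\le K^{-2/3}$. By Markov's inequality, $\Omega$ fails with probability $O(K_0^{-1/6})$.

Put $Y'_v=Y_v/(1+\overline Y)$. On $\Omega$, the inequality $\|G^K_{vv}\|\le C_0$ implies $Y'_v\le CK^{7/6}$. So Lemma~\ref{le_tail} gives
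$$
\Prob[Y'_v>t,\ \Omega]\le C(t^{-8/7}+1/n)\qquad(CK_0^{7/6}\le t\le n).
$$
Integrating up to $\max_vY'_v=o(n)$ proves (2) with $Y'$ in place of $Y$.

Finally, $Y_v\le t\tr\im G_{vv}(it/n)$ for $t\ge1$, so $Y_v$ is tight by (1). If $\overline Y$ were not tight, then with probability bounded away from zero $Y'_v$ would be near $0$ for most $v$, while its average would be near $1$. This contradicts (2) for $Y'$. So $\overline Y$ is tight, and (2) follows. \qed

\section{Proof of the Gaussian Lemma}\label{se_gauss}

Fix a law $\mu_0$, carried by $W^q$, in the support of the distribution of $\mu$. It has a finite second moment. There are events of probability $e^{-o(n)}$ on which the empirical law tends to $\mu_0$ and the cover tends locally to the tree. We condition on these events, so that the Shannon entropy of $\sigma$ is $H(\sigma)=r\log n!-o(n)$.

All operators below act on $q$ copies of their spaces, and we set $\nu=q\dim\cC$. We write $\Ent$ for differential entropy.

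\subsection{The Counting Inequality}

Let $Z$ be a random labelling of the edges by a countable alphabet, and let $Z^\star$ be the list of its $n$ stars. Suppose that $n_{e,s}$ edges of type $e$ have the label $s$. Given $Z^\star$, there are at most $\prod_{e,s}n_{e,s}!$ choices for $\sigma$. Hence
$$
H(Z\,|\,\sigma)=H(Z^\star)+H(\sigma\,|\,Z^\star)-H(\sigma)\le H(Z^\star)-\sum_e\EE\log\frac{n!}{\prod_sn_{e,s}!}+o(n).
$$
Also $H(Z^\star)$ is at most $n$ times the entropy of the star at a random vertex.

Now let $Z$ be a random $\cC^q$-valued function with $\EE|Z|^2=O(n)$. Suppose that its empirical star law converges in probability to a fixed law with a bounded density. Apply the inequality above to $Z$ rounded to a lattice, let $n\to\infty$, and then let the mesh tend to zero. A star has dimension $2\nu$, and the edge types have total dimension $\nu$, so the logarithms of the mesh cancel. We get
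\begin{equation}\label{eq_count}
\limsup_n\ n^{-1}\Ent(Z\,|\,\sigma)\le\Ent(\mbox{star})-\sum_e\Ent(\mbox{edge of type }e).
\end{equation}

\subsection{Adding a Gaussian Wave}

Let $z=i\eta$, with $\eta>0$ small and fixed. The linearization of \eqref{eq_dyson} is equivalent to $1-\cL$. By (P2), the equation with $b-z$ in place of $b$ therefore has a solution $\Gamma(z)$ near $\Gamma$. Letting $\cT$ grow in Subsection~\ref{su_pencils} shows that $g(z)$ and $\Gamma_h(z)$ are blocks of the resolvents of $L$ on the tree and on its branches. Furthermore
\begin{align}
\nonumber
\mathcal D&:=\lim_n n^{-1}\log|\det(L_\sigma-z)|\\
&\phantom{:}=\log|\det(b-z-\Gamma(z))|-\sum_e\log|\det(1-\Gamma_{\bar h}(z)\Gamma_h(z))| .\label{eq_bethe}
\end{align}
Indeed, the equation in \eqref{eq_dyson} says that the last expression is stationary in $\Gamma$. So both sides have the same derivative in $z$ throughout the upper half-plane, and they agree asymptotically at infinity. (For scalar Jacobi matrices this formula is in \cite{BBGSS}.)

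Apply \eqref{eq_count} to $Z=\psi+\eta^{1/2}G(z)\xi$, where $\xi$ is standard complex white noise. The added field has bounded covariance, so the empirical star law converges. The left side of \eqref{eq_count} is $\nu\log(\pi e\eta)-2\mathcal D$.

On the right side, change the variables of the star to $\bigl((L-z)Z(o),x\bigr)$, and those of an edge to $(x_h,x'_h)$, using $\Gamma(z)$. By \eqref{eq_bethe}, the Jacobians contribute exactly $-2\mathcal D$. In the limit $(L-z)Z=\eta^{1/2}\xi-z\psi$, whose entropy at $o$ is at most $\nu\log(\pi e(\eta+C\eta^2))$. Therefore
$$
\Ent(x)-\sum_e\Ent(x_h,x'_h)\ge-C\eta .
$$
The amplitudes $x_h$ of the added field depend on $\xi$ in disjoint branches. So they are independent, with covariances $\im\Gamma_h(z)$, and the same holds for the pair $x_h,x'_h$.

Let $\eta\to0$, and apply the result to multiples of $\psi$. If $w$ has the law $\mu_0$ and is independent of $y$, we conclude that for all $t>0$,
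\begin{equation}\label{eq_Phi}
\Phi(t):=\Ent(x)-\sum_e\Ent(x_h,x'_h)\ge0\qquad\mbox{for the star }w+t^{1/2}y .
\end{equation}

\subsection{The Case of Equality}

The functional in \eqref{eq_Phi} is invariant under scaling and vanishes for $y$. So $\Phi(t)\to0$ as $t\to\infty$.

Let $s$ and $s_e$ be the gradients, for $\re\langle\ ,\ \rangle_*$, of the logarithms of the densities of $\hat w=w+t^{1/2}y$ and of $\hat w_h$. Then $s_e(\hat w_h)=\EE[s(\hat w)_h\,|\,\hat w_h]$. By de Bruijn's identity and \eqref{eq_frame}, $\Phi'(t)$ is a positive multiple of
$$
\EE|s|_*^2-\sum_e\EE|s_e|_*^2=\sum_h\EE\,\Theta_h\bigl(s(\hat w)_h-s_e(\hat w_h)\bigr)\ge0 .
$$
So $\Phi$ is nonnegative and nondecreasing, and tends to zero. Hence it vanishes identically.

Fix $t=1$. We now know that $s(\hat w)_h=s_e(\hat w_h)$ for all $\hat w\in W^q$. In other words, applying the smooth maps $s_e$ edge by edge takes solutions on the tree to solutions. Differentiating twice shows that, for any solutions $\psi,\psi',\psi''$,
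$$
a\longmapsto {\rm D}^2s_e(\psi(a))\,[\psi'(a),\psi''(a)]
$$
is a solution.

Take $\psi,\psi',\psi''$ to be combinations of the columns of $\im g$ at $o$. These have arbitrary stars at $o$. They tend to zero by (P1), and have bounded norms on spheres by \eqref{eq_sphere}. So the norm of the displayed solution on large spheres tends to zero. By \eqref{eq_poisson} and \eqref{eq_sphere}, it vanishes at $o$. Hence ${\rm D}^2s_e=0$.

Thus $s$ is affine, and its linear part lies in $M_q(\cA)$. So $w+y$ is Gaussian, with covariance in $M_q(\cA)$. Dividing characteristic functions gives the same for $w$. The mean of $w$ is a solution on the cover of degree one, so it is zero by (P3). \qed

\section{Proof of the Cauchy Lemma}\label{se_cauchy}

It suffices to treat $K\ge3$. Let $\Lambda(\zeta)=\{\sfq=X_K(\zeta)\sfp\}\subset\mathbf E_K\oplus\mathbf E_K$, and let $\Lambda_\infty=\{\sfp=0\}$.

For finite $n$, cut the sampled edges, which are distinct with high probability. By \eqref{eq_pq}, $\Lambda(\zeta)$ is the space of boundary data of all solutions of the equation $(L-\zeta/n)\psi=0$ on the cut cover. In the limit, $\Lambda(\zeta)$ is a meromorphic map to a Grassmannian, so it is defined for every $\zeta$. The subspace $\Lambda=\Lambda(0)$ is Lagrangian for \eqref{eq_sympl}.

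\subsection{Three Invariance Properties}

First, $\Lambda$ is invariant under $\cA$. Take $\zeta=i\epsilon$ and $z=\zeta/n$. Let $\psi_1,\psi_2$ be solutions on the cut cover, with boundary data $\mathbf d_1,\mathbf d_2$. Their stars are within $|z|\,|\psi_j(v)|$ of $W$. For $M\in\cA$, sum $\omega(w_1(v),Mw_2(v))$ over all $v$. The uncut edges cancel, and we get
$$
|\omega(\mathbf d_1,M\mathbf d_2)|\le C\,|z|\,|\psi_1|\,|\psi_2|,\qquad |z|\,|\psi_j|^2=|\im\langle\sfp_j,\sfq_j\rangle_*| .
$$
Let $n\to\infty$ and then $\epsilon\to0$. Since $\im\langle\sfp,\sfq\rangle_*=0$ on $\Lambda$, we find that $M\Lambda$ is $\omega$-orthogonal to $\Lambda$. So $M\Lambda\subset\Lambda$.

Second, the law of $\Lambda$ is invariant under the unitary group of $\cA'_K$, acting on both $\sfp$ and $\sfq$. Such a map commutes with all the cross-covariances of the Gaussian vectors $\mathbf u_j$. So it preserves their joint law, given the $\lambda_j$. Now let $t\to\infty$ in \eqref{eq_X}.

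Third, let $\tau_e$ exchange the data $u^-$ of the first two sampled edges of type $e$. It corresponds to composing one of the permutations with a transposition. This preserves the joint law of $\sigma$ and the sample, so $\tau_e$ preserves the law of $\Lambda$. The map $\tau_e$ is symplectic and commutes with $\cA$. It preserves the subspaces $\sfq=\pm i\sfp$, because these are defined by separate conditions on the data $u^+$ and $u^-$. Hence it commutes with $\sfj$.

\subsection{The Group They Generate}

Let $\cU$ be the compact group of $\omega$-symplectic maps that commute with $\sfj$ and with $\cA$. It acts transitively on the $\cA$-invariant Lagrangians, and the stabilizer of $\Lambda_\infty$ is the unitary group of $\cA'_K$. With $\ell=Kn_i$, this homogeneous space is the product over $i$ of Dyson's spaces
$$
U(\ell)/O(\ell),\qquad (U(\ell)\times U(\ell))/U(\ell),\qquad U(2\ell)/Sp(\ell),
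$$
according as $\beta_i=1,2,4$.

Let $\mathfrak h_i\subset\mathfrak s_i$ be the semisimple parts of the Lie algebras of the $i$-th stabilizer and group. The quotient $\mathfrak s_i/\mathfrak h_i$ is the space of traceless Hermitian matrices over $\FF_i$, which is an irreducible $\mathfrak h_i$-module. So $\mathfrak h_i$ is a maximal subalgebra of $\mathfrak s_i$.

The elements of $\cU$ that preserve the law of $\Lambda$ form a closed subgroup. Its Lie algebra contains $\mathfrak h_i$ and $\tau_e\mathfrak h_i\tau_e^{-1}$. Choose $e$ such that $\cA_i$ acts nontrivially on $\cE_e$. The $i$-th components of $\Lambda_\infty$ and $\tau_e\Lambda_\infty$ meet in a proper, nonzero subspace: vectors on the first edge are moved out of $\Lambda_\infty$, and those on the third are fixed.

If $\tau_e$ normalized $\mathfrak h_i$, this subspace would be invariant under both $\cA_i$ and $\mathfrak h_i$. That is impossible, because $\mathfrak h_i$ acts irreducibly on $\FF_i^\ell$. Hence the Lie algebra contains every $\mathfrak s_i$.

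Write the eigenvalues of the $i$-th component of $\Lambda$, viewed as a graph, as $\cot(\theta_j/2)$, allowing $\theta_j=0$. The orbits of the group of $\mathfrak s_i$ are the level sets of $\vartheta_i=\sum_j\theta_j\bmod 2\pi$. So, given all the $\vartheta_i$, the components are independent, and each has the Cauchy law conditioned on $\vartheta_i$.

In particular $\Lambda\cap\Lambda_\infty=0$ almost surely. So $X_K$ has no pole at $0$, and $X_K(0)\in\cA'_K$. Each $\mathbf u_j$ is almost surely nonzero, so no $\lambda_j$ is zero.

\subsection{Removing the Conditioning}

We use a computation of Hua \cite{Hua}. Let $X$ be an $\ell\times\ell$ Cauchy matrix, with upper left corner $X'$ of size $\ell-1$ and last column $(v,x)$. Then $\vartheta(X)-\vartheta(X')=2\arg\kappa$, where
$$
\kappa=x+i-v^*(X'+i)^{-1}v .
$$
In the quaternionic case this is evaluated in an eigenbasis of $X'$.

Use the variables $X'$, $v'=(1+X'^2)^{-1/2}v$ and $\re\kappa$. We have $\im\kappa=1+|v'|^2$, and the density becomes the Cauchy density of $X'$ times a multiple of $|\kappa|^{-\beta(\ell-1)-2}$. So $X'$ is Cauchy, and $\arg\kappa$ is independent of $X'$, with density proportional to $\sin^{\beta(\ell-1)}$ on $(0,\pi)$.

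Each fixed nonzero Fourier coefficient of $2\arg\kappa$ therefore has modulus at most $1-c/\ell$. Since $\sum1/\ell$ diverges, the density of the sum of these increments from $\ell+1$ to $\ell'$ tends uniformly to a constant as $\ell'\to\infty$. So if an $\ell'\times\ell'$ Cauchy matrix is conditioned on any value of $\vartheta$, its $\ell\times\ell$ corner tends to the Cauchy law in total variation, uniformly in that value.

Finally, $X_K(0)$ is a corner of $X_{K'}(0)$. Letting $K'\to\infty$ proves the lemma. \qed

\section{Proofs of the Main Theorems}\label{se_finish}

\subsection{Proof of Theorem~\ref{th_poly}}\label{su_finish_poly}

Take any subsequential limit as in Section~\ref{se_outline}, and couple so that the convergence is almost sure. Let
$$
\Delta_{jl}=\lim_n n^{-1}\langle u_j,\Delta u_l\rangle .
$$
By Lemma~\ref{le_local}(2), this is a second moment of the limiting Gaussian law. Its cross-covariances lie in $\cA$. So Lemma~\ref{le_algebra}(3), applied to $u_l$ and to $iu_l$, and the law of large numbers give
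\begin{equation}\label{eq_gram}
\Delta_{jl}=\lim_K K^{-1}\langle\mathbf u_j,d\,\mathbf u_l\rangle_* .
\end{equation}
Let $\cK$ be the compact operator on $\ell^2$ with entries $\Delta_{jl}/\lambda_j$.

We use the following observation twice. Suppose that, for each $q$, a sequence of matrices $\cK_s$ is eventually within $\epsilon_q$ of $\sum_{j\le q}\lambda_j^{-1}(\Delta_sv_j)v_j^*$, where $\epsilon_q\to0$. Suppose also that the $\Delta_s$ are bounded, that the Gram matrices of the vectors $v_j=v_j(s)$ are asymptotically bounded uniformly in $q$, and that $v_j^*\Delta_sv_l\to\Delta_{jl}$. Then the zeros of $\det(1-\zeta\cK_s+o(1))$ converge to the reciprocals of the nonzero eigenvalues of $\cK$, for any holomorphic error $o(1)$ that is locally uniform in norm.

Indeed, we have $(1-\zeta AA')^{-1}=1+\zeta A(1-\zeta A'A)^{-1}A'$. This identity bounds the resolvents of the finite rank sums, uniformly in large $q$, on any contour that avoids these reciprocals. Rouch\'e's theorem for matrices then applies.

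First take $\cK_n=\Delta L_\sigma^{-1}/n$. Since no $\lambda_j$ tends to zero,
$$
b(E+\zeta/n)+J_\sigma=\bigl(1-\zeta\cK_n+O(1/n)\bigr)L_\sigma .
$$
By Lemma~\ref{le_reduce}(2), $\cN_n(E)$ converges to the reciprocals of the nonzero eigenvalues of $\cK$.

Next take $\cK_K=dX_K(0)/K$. Condition on the $\lambda_j$ and the limiting laws. By \eqref{eq_X}, the remainder $X_K(0)-\sum_{j\le q}\lambda_j^{-1}\mathbf u_j\mathbf u_j^*$ is a limit in probability of sums $\sum_{j>q}c_j\mathbf u_j\mathbf u_j^*$ with $|c_j|\le1/|\lambda_j|$. By orthonormality, its off-diagonal blocks have second moment at most $C\sum_{j>q}\lambda_j^{-2}$. Its diagonal blocks are limits of quadratic forms in Gaussian variables, so they have finite second moments.

Hence the Hilbert--Schmidt norm of the remainder, divided by $K$, is eventually at most $C(\sum_{j>q}\lambda_j^{-2})^{1/2}$. By \eqref{eq_gram}, the reciprocals of the nonzero eigenvalues of $\cK_K$ converge to the same limit as $\cN_n(E)$.

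By Lemma~\ref{le_cauchy}, these reciprocals are the numbers $(K/d_i)\tan(\theta_j/2)$ for $d_i\ne0$, each with multiplicity $m_i$. The angles form independent circular $\beta_i$-ensembles of sizes $Kn_i$. So the limit is
$$
\sum_{i\,:\,d_i\ne0}m_i\Sine_{\beta_i}(\rho_i),\qquad\rho_i=n_i|d_i|/\pi .
$$
It does not depend on the subsequence.

In view of \eqref{eq_sumrule}, it remains to show that $d\ge0$. All of the above applies at each energy $t$ in an interval about $E$, and $d$ is continuous in $t$. The expected number of points of $\cN_n(t)$ in $(0,1)$, integrated over this interval, tends to $\int\rho$. So Fatou's lemma and \eqref{eq_sumrule} give
$$
\int\sum_im_in_i|d_i|\,dt\le\pi\int\rho\,dt=\int\sum_im_in_id_i\,dt .
$$
Hence $d\ge0$ for almost every $t$, and by continuity at $E$. \qed

\subsection{Proof of Theorems~\ref{th_adj} and \ref{th_jacobi}}

By (F1), $\rho(E)>0$ at all but finitely many points of the spectrum. We must check that these energies are dispersive, and compute $\cA$.

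For a directed edge $f\colon v\to v'$ of $B$, let $\gamma_f$ be the Green's function at $v'$ of the branch of the universal cover beyond $f$. The twist can be trivialized on a tree, so $\gamma_f$ is a scalar. Outside a finite set of energies, its boundary value is finite and nonzero. Write $f\to f'$ when $f,f'$ form a non-backtracking walk. Then
$$
\gamma_f^{-1}=a_{v'}-E-\sum_{f\to f'}\alpha_{f'}^2\gamma_{f'},\qquad
\im\gamma_f=|\gamma_f|^2\sum_{f\to f'}\alpha_{f'}^2\im\gamma_{f'} .
$$

Let $B'$ be the graph obtained from $B$ by repeatedly pruning leaves. Since $\chi(B)<0$, it has a vertex of degree at least three, and its non-backtracking walk is irreducible. As $\rho(E)>0$, it follows that $\im\gamma_f>0$ exactly when the branch beyond $f$ is infinite.

On $B'$, the numbers $|\gamma_f|^2\alpha_{f'}^2\im\gamma_{f'}/\im\gamma_f$ are transition probabilities. They are bounded away from $1$ at vertices of degree at least three. So products of the $\alpha_f\gamma_f$ along long non-backtracking walks tend to zero. Up to bounded factors these products are the entries of the Green's function, so $E$ is dispersive.

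Carry out the proof of Lemma~\ref{le_reduce} with $\Pi=1$ and $\cC_f=\CC^k$, where $c_f$ is evaluation at the tail of $f$ followed by an invertible matrix. Then $N_f=O_f$ if the branch beyond $f$ is finite, and $N_f=0$ otherwise. So the reduction keeps the data on the edges of $B'$ and discards the others. As amplitudes we may use $x_f=\alpha_fU_f\psi(v')+\alpha_f^2\gamma_f\psi(v)$, and $\tilde x_f$ with $\bar\gamma_f$ in place of $\gamma_f$. On $B'$ they satisfy
$$
x_f=-\alpha_f\gamma_fU_f\sum_{f\to f'}x_{f'},\qquad
\tilde x_f=-\alpha_f\bar\gamma_fU_f\sum_{f\to f'}\tilde x_{f'} .
$$

By the proof of Lemma~\ref{le_algebra}, a linear element of $\cA$ acts on each $x_f$ by a linear map $M_f$. An antilinear element carries $x_f$ to $\tilde x_f$ by an antilinear map $M_f$. In both cases $M_fU_f=U_fM_{f'}$ whenever $f\to f'$.

Two edges that leave a vertex of degree at least three have a common predecessor, so they have the same $M_f$. It follows that the element is determined by one real-linear map of $\CC^k$, and that this map commutes with the holonomy. Conversely, every such map gives a symmetry.

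So $\cA$ is the real commutant of the holonomy. By Schur's lemma it is $M_2(\RR)$, $\CC$ or $\HH$, according as $\beta=1$, $2$ or $4$. In each case it is simple, and $m_1$ equals $1$, $1$ or $2$ respectively. Theorem~\ref{th_jacobi} now follows from Subsection~\ref{su_finish_poly}. Theorem~\ref{th_adj} is the case $k=1$, $a_v=0$ and $\alpha_f=U_f=1$. \qed

\begin{thebibliography}{BBGSS24}

\bibitem[AW15]{AW} M.~Aizenman and S.~Warzel, \emph{On the ubiquity of the Cauchy distribution in spectral problems}, Probab. Theory Related Fields \textbf{163} (2015).

\bibitem[Ana17]{Ana} N.~Anantharaman, \emph{Some relations between the spectra of simple and non-backtracking random walks}, preprint, 2017.

\bibitem[And13]{And} G.~W. Anderson, \emph{Convergence of the largest singular value of a polynomial in independent Wigner matrices}, Ann. Probab. \textbf{41} (2013).

\bibitem[AFH15]{AFH} O.~Angel, J.~Friedman, and S.~Hoory, \emph{The non-backtracking spectrum of the universal cover of a graph}, Trans. Amer. Math. Soc. \textbf{367} (2015).

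\bibitem[BS19]{BS} \'A.~Backhausz and B.~Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. \textbf{47} (2019).

\bibitem[BBGSS24]{BBGSS} J.~Banks, J.~Breuer, J.~Garza-Vargas, E.~Seelig, and B.~Simon, \emph{A useful formula for periodic Jacobi matrices on trees}, Proc. Natl. Acad. Sci. USA \textbf{121} (2024).

\bibitem[BHKY17]{BHKY} R.~Bauerschmidt, J.~Huang, A.~Knowles, and H.-T. Yau, \emph{Bulk eigenvalue statistics for random regular graphs}, Ann. Probab. \textbf{45} (2017).

\bibitem[BHY19]{BHY} R.~Bauerschmidt, J.~Huang, and H.-T. Yau, \emph{Local Kesten--McKay law for random regular graphs}, Comm. Math. Phys. \textbf{369} (2019).

\bibitem[Bor20]{Bor} C.~Bordenave, \emph{A new proof of Friedman's second eigenvalue theorem and its extension to random lifts}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[BC19]{BC} C.~Bordenave and B.~Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. \textbf{190} (2019).

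\bibitem[BO01]{BO} A.~Borodin and G.~Olshanski, \emph{Infinite random matrices and ergodic measures}, Comm. Math. Phys. \textbf{223} (2001).

\bibitem[Bow10]{Bow} L.~Bowen, \emph{The ergodic theory of free group actions: entropy and the $f$-invariant}, Groups Geom. Dyn. \textbf{4} (2010).

\bibitem[DM26]{DM} A.~Dembo and T.~McKenzie, \emph{The Gaussian wave for graphs of finite cone type}, arXiv:2603.04386.

\bibitem[Dys62]{Dy} F.~J. Dyson, \emph{The threefold way}, J. Math. Phys. \textbf{3} (1962).

\bibitem[For10]{For} P.~J. Forrester, \emph{Log-gases and random matrices}, Princeton University Press, 2010.

\bibitem[Fri03]{Fr03} J.~Friedman, \emph{Relative expanders or weakly relatively Ramanujan graphs}, Duke Math. J. \textbf{118} (2003).

\bibitem[Fri08]{Fr08} J.~Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. \textbf{195} (2008).

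\bibitem[FK19a]{FK1} J.~Friedman and D.~Kohler, \emph{On the relativized Alon second eigenvalue conjecture I: main theorems, examples, and outline of proof}, arXiv:1911.05688.

\bibitem[FK19b]{FK2} J.~Friedman and D.~Kohler, \emph{On the relativized Alon eigenvalue conjecture II: asymptotic expansion theorems for walks}, preprint, 2019.

\bibitem[Haa79]{Haa} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

\bibitem[HHW26]{HHW} Y.~He, J.~Huang, and X.~Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.

\bibitem[Hua63]{Hua} L.~K. Hua, \emph{Harmonic analysis of functions of several complex variables in the classical domains}, Amer. Math. Soc., 1963.

\bibitem[HMY24]{HMY} J.~Huang, T.~McKenzie, and H.-T. Yau, \emph{Ramanujan property and edge universality of random regular graphs}, arXiv:2412.20263.

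\bibitem[HX26]{HX} J.~Huang and R.~Xu, \emph{Local law and eigenvector delocalization for random lifts}, arXiv:2610.37463.

\bibitem[JMRR99]{JMRR} D.~Jakobson, S.~D. Miller, I.~Rivin, and Z.~Rudnick, \emph{Eigenvalue spacings for regular graphs}, Emerging applications of number theory, Springer, 1999.

\bibitem[Ope26]{OAI} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint, September 2026, github.com/openai/math.

\bibitem[Sau03]{Sau} R.~Sauer, \emph{Power series over the group ring of a free group and applications to Novikov--Shubin invariants}, High-dimensional manifold topology, World Scientific, 2003.

\end{thebibliography}

\end{document}
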